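\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\GS}{Gy\'arf\'as--Sumner}
\DeclareMathOperator{\uc}{uc}

\title{The fractional \GS{} conjecture\\ and Boolean combinations of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
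\maketitle

\begin{abstract}
The \GS{} conjecture asserts that, in graphs excluding a fixed forest as an induced subgraph, the chromatic number is bounded by a function of the clique number. We prove this for the fractional chromatic number. In particular, if the clique number is bounded, then such graphs have independent sets of linear size and logarithmic chromatic number. The proof finds a copy of the forest that is rainbow in any fixed number of prescribed proper colorings. As a consequence, fractional $\chi$-boundedness extends to all Boolean combinations of a forest-free graph with equivalence graphs that are monotone in the forest-free graph. The last two results are false for the ordinary chromatic number.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A basic question about a graph class is whether cliques are the only reason for its members to need many colors. Classes for which this is so are called \emph{$\chi$-bounded} (see the survey \cite{SS20}). Gy\'arf\'as \cite{Gya87} asked how this property behaves under unions and intersections of graphs. Adenwalla, Braunfeld, Sylvester, and Zamaraev \cite{ABSZ24} took up the question for arbitrary Boolean combinations; see also \cite{CKS25,ABHSZ26}.

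Several of the positive results in \cite{ABSZ24} follow one pattern. One shows that the combined graphs exclude an induced star or an induced matching, and then applies a classical theorem about that particular forest. The central open problem of the area says that every forest would do. The \emph{\GS{} conjecture} \cite{Gya75,Sum81} states that the class of $F$-free graphs is $\chi$-bounded for every forest $F$. By a theorem of Erd\H{o}s \cite{Erd59}, no other graph $F$ can have this property.

The conjecture is known for special trees, including paths \cite{Gya87} and trees of radius two \cite{KP94}, and within special classes, such as graphs of bounded boxicity \cite{DY26}. For a general tree, a graph of bounded clique number and large chromatic number contains an induced subdivision of the tree \cite{Sco97}, and also a copy in which all paths starting at the root are induced \cite{NSS24a}. Chudnovsky, Scott, Seymour, and Spirkl \cite{CSSS20} proved that sparse $F$-free graphs contain two anticomplete sets of linear size.

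The conjecture implies that $n$-vertex $F$-free graphs of bounded clique number have independent sets of size $\Omega(n)$. Nguyen, Scott, and Seymour \cite{NSS24b} studied this consequence and its weighted form, the \emph{fractional} \GS{} conjecture. They proved both for a family of trees called multibrooms. For general forests they obtained independent sets of size $n^{1-o(1)}$, which to our knowledge was the best bound available.

\paragraph{Forbidden forests.}
Our main result proves the fractional conjecture for every forest. We write $\chi_f$ for the fractional chromatic number.

\begin{theorem}\label{th:main}
For every forest $F$ and every $k\in\bN$ there exists $C$ such that every $F$-free graph $G$ with $\omega(G)\le k$ satisfies $\chi_f(G)\le C$.
\end{theorem}

Thus such a graph on $n$ vertices has an independent set of size at least $n/C$, and its chromatic number is at most $1+C\ln n$ (Corollary~\ref{cor:linear}). We do not prove the \GS{} conjecture itself.

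\paragraph{Rainbow forests.}
We derive Theorem~\ref{th:main} from a stronger statement. Given a list of colorings of a graph, call a subgraph \emph{rainbow} if each of the colorings is injective on its vertices.

\begin{theorem}\label{th:rainbow}
For every forest $F$ and all $k,d\in\bN$ there exists $C$ with the following property. If $\omega(G)\le k$ and $\chi_f(G)>C$, then for any $d$ proper colorings of $G$ there is a rainbow induced copy of $F$ in $G$.
\end{theorem}

There is no restriction on the number of colors. Scott and Seymour \cite{SS17} proved that graphs of bounded clique number and large chromatic number contain long rainbow induced paths in every proper coloring. With the ordinary chromatic number, such a statement already fails for the claw $K_{1,3}$ \cite{KT92}. Theorem~\ref{th:rainbow} shows that this failure disappears in the fractional setting.

\paragraph{Boolean functions of graphs.}
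Chaniotis, Koerts, and Spirkl \cite{CKS25} showed that intersections of line graphs with complete multipartite graphs are not $\chi$-bounded. So $\chi$-boundedness can be lost when a claw-free graph is combined with a single equivalence graph. In contrast, Theorem~\ref{th:rainbow} gives the following, where $\cE$ is the class of equivalence graphs.

\begin{theorem}\label{th:boolean}
Let $\cX$ be the class of $F$-free graphs for some forest $F$, and let $f:\zo^{1+d}\to\zo$ be non-decreasing in its first variable. Then $f(\cX,\cE,\ldots,\cE)$ is fractionally $\chi$-bounded.
\end{theorem}

\paragraph{Outline of the proof.}
Call a vertex set \emph{uniquely covered} if, for some set $B$ disjoint from it, each of its vertices has exactly one neighbor in $B$. If we can repeatedly pass to uniquely covered sets of large fractional chromatic number, then a short argument builds any tree, one vertex at a time (Section~\ref{sec:forests}).

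The main work is to find the tree when there are no such sets (Section~\ref{sec:trees}). In that case, for every weighting of the vertices, the vertices of approximately equal weighted degree induce a graph of bounded fractional chromatic number. In Section~\ref{sec:flows} we use this to construct a flow on the edges together with a potential on the vertices. Suppose that we have random induced trees whose roots are extreme for this potential. Then several of them can be joined through a common neighbor, chosen along the flow, without creating unwanted edges. We cannot force the roots to be extreme for one prescribed potential. Instead we construct many potentials, one inside another, and maintain that the root is extreme for many of them.

Some ingredients are familiar. Sampling at the scale of the degree to isolate one neighbor goes back at least to \cite{VV86}. Selecting color classes at random is how the fractional chromatic number is bounded in terms of the local chromatic number \cite{KPS05}. The product form of an entropy-maximizing flow is the principle behind matrix scaling \cite{Sin67}. Nested covers are a standard device in $\chi$-boundedness \cite{SS20}.

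\section{Preliminaries}

In this section, we fix notation and collect a few elementary facts. We write $\bN$ for the positive integers and $[n]$ for $\{1,\ldots,n\}$. For a real function $\nu$ and a finite set $X$, we put $\nu(X)=\sum_{x\in X}\nu(x)$.

\subsection{Graphs}

Graphs are finite and simple. We write $N(v)$ for the neighborhood of $v$, $G[X]$ for the subgraph induced by $X$, and $\alpha(G)$, $\omega(G)$, $\chi(G)$ for the independence, clique, and chromatic numbers. A graph is \emph{$F$-free} if none of its induced subgraphs is isomorphic to $F$. A \emph{proper coloring} is a real-valued function on the vertices that takes different values on adjacent vertices. In particular, colors can be compared.

\paragraph{Binomial trees.}
The rooted tree $T_0$ is a single vertex. The rooted tree $T_n$ consists of a root whose children are the roots of disjoint copies of $T_0,\ldots,T_{n-1}$. Equivalently, $T_{n+1}$ is obtained from two copies of $T_n$ by making the root of the second a child of the root of the first. The tree $T_n$ has $2^n$ vertices, and for $j\le n$ it contains $T_j$ as a subtree with the same root.

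\begin{observation}\label{obs:binomial}
\leavevmode
\begin{enumerate}
\item[(1)] Every forest is an induced subgraph of $T_s$ for some $s\in\bN$.
\item[(2)] Let $0\le n<s$, and let $J$ be obtained from $s$ disjoint copies of $T_n$ by adding a vertex $b$ adjacent to their roots. If $z$ is $b$ or one of these roots, then $J$ contains an induced copy of $T_{n+1}$ rooted at $z$.
\end{enumerate}
\end{observation}
\begin{proof}
Every forest is an induced subgraph of a tree. A rooted tree with $t$ vertices embeds in $T_{t-1}$ with its root preserved, as one sees by deleting an edge at the root and using induction. Subtrees of a tree are induced, so (1) follows.

For (2) with $z=b$, take $T_0,\ldots,T_n$ from $n+1$ different copies. Otherwise, take the copy rooted at $z$, together with a copy of $T_n$ rooted at $b$ that is assembled from $n$ of the other copies.
\end{proof}

\subsection{Fractional chromatic number}

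The \emph{fractional chromatic number} $\chi_f(G)$ is the least $C\ge 1$ for which some random independent set contains every vertex with probability at least $1/C$. We abbreviate $\chi_f(G[X])$ to $\chi_f(X)$. A class is \emph{fractionally $\chi$-bounded} if $\chi_f$ is bounded by a function of $\omega$ on the induced subgraphs of its members.

A probability measure $\mu$ on $V(G)$ is \emph{$\eta$-diffuse} if every independent set has measure at most $\eta$. The following facts are standard (see e.g.\ \cite{SU97}).

\begin{observation}\label{obs:fractional}
Let $G$ be a non-empty graph, let $X,X'\subseteq V(G)$, and let $C\ge1$.
\begin{enumerate}
\item[(1)] If $\chi_f(X)\le C$, then some random independent subset of $X$ contains each vertex of $X$ with probability exactly $1/C$. Hence $X$ has an independent subset of size at least $|X|/C$, and $\mu(X)\le C\eta$ for every $\eta$-diffuse $\mu$.
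\item[(2)] $\chi_f(X\cup X')\le\chi_f(X)+\chi_f(X')$.
\item[(3)] Suppose that a random set $Y$ always satisfies $\chi_f(Y)\le C$, and contains each vertex of $X$ with probability at least $p$. Then $\chi_f(X)\le C/p$.
\item[(4)] $G$ has a $(1/\chi_f(G))$-diffuse measure.
\end{enumerate}
\end{observation}

For (3), first sample $Y$ and then sample an independent subset of $Y$. Item (4) is linear programming duality.

\subsection{Boolean functions of graphs}

We use the notation of \cite{ABSZ24}. For graphs $H_1,\ldots,H_r$ with a common vertex set and $f:\zo^r\to\zo$, two distinct vertices are adjacent in $f(H_1,\ldots,H_r)$ when $f$ evaluates to $1$ on their $r$ adjacency bits. The class $f(\cX_1,\ldots,\cX_r)$ consists of all such graphs with $H_i\in\cX_i$. We write $\wedge$, $\vee$, and $\overline{H}$ for intersection, union, and complement. An \emph{equivalence graph} is a disjoint union of complete graphs.

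\begin{observation}\label{obs:union}
We have $\chi_f(H_1\vee H_2)\le\chi_f(H_1)\chi_f(H_2)$, and $\chi_f(G)$ is the maximum of $\chi_f$ over the components of $G$.
\end{observation}

Indeed, sample the relevant random independent sets independently. Take their intersection in the first case and their union in the second.

\section{Unique covers and flows}\label{sec:flows}

In this section, we develop two tools for graphs in which all uniquely covered sets have small fractional chromatic number. Section~\ref{sec:degrees} deals with weighted degrees, and Section~\ref{sec:flow} constructs the flow.

\subsection{Weighted degrees}\label{sec:degrees}

\begin{definition}
A set $X\subseteq V(G)$ is \emph{uniquely covered} by $B\subseteq V(G)\setminus X$ if every vertex of $X$ has exactly one neighbor in $B$. We denote by $\uc(G)$ the maximum of $\chi_f(X)$ over all uniquely covered sets $X$.
\end{definition}

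The set $N(b)$ is uniquely covered by $\{b\}$, so $\chi_f(N(b))\le\uc(G)$ for every vertex $b$.

\begin{lemma}\label{lem:degrees}
Let $\uc(G)\le M$, where $M\ge1$. Let $\nu:V(G)\to[0,\infty)$, $t>0$, and $j\in\bN$. Then the set $X=\{x: t\le\nu(N(x))\le 2^jt\}$ satisfies $\chi_f(X)\le16jM$.
\end{lemma}
\begin{proof}
By Observation~\ref{obs:fractional}(2), we may assume that $j=1$. Put each vertex $b$ into a set $B$ independently with probability $p_b$, where $p_b=\nu(b)/(4t)$ if $\nu(b)\le2t$, and $p_b=0$ otherwise. For $x\in X$ we have $1/4\le\sum_{b\in N(x)}p_b\le1/2$. So $x$ has exactly one neighbor in $B$ with probability
\[
\sum_{b\in N(x)}p_b\prod_{b'\in N(x)\setminus\{b\}}(1-p_{b'})\ \ge\ \frac14\cdot\frac12 .
\]
Independently of this, $x\notin B$ with probability at least $1/2$. Now apply Observation~\ref{obs:fractional}(3) to the set of vertices outside $B$ that have exactly one neighbor in $B$.
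\end{proof}

\subsection{A flow spread over color classes}\label{sec:flow}

Let $\varphi_1,\ldots,\varphi_m$ be proper colorings of $G[W]$. A \emph{class} is a color class of one of these colorings. Classes of different colorings are regarded as different objects, even if they coincide as sets. Thus every class is an independent set, and every vertex of $W$ lies in exactly $m$ classes.

The next lemma gives a flow in which no vertex sends much into any one class. Apart from boundedly many classes for each sender, the flow on an edge is a product of a factor depending on the sender and a factor depending on the receiver.

\begin{lemma}\label{lem:flow}
Let $M\ge1$, $m\in\bN$, and $\delta>0$, and put
\[
h=\lceil4m/\delta\rceil,\qquad M'=2^{m+h+5}(h+2)M.
\]
Let $\uc(G)\le M$, let $\mu$ be a $2^{-m-h-2}$-diffuse measure with support $W$, and let $\varphi_1,\ldots,\varphi_m$ be proper colorings of $G[W]$. Then there exist
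\begin{itemize}
\item a set $W'\subseteq W$ with $\mu(W')\ge1/2$;
\item functions $\kappa:W\to(0,1]$ and $\beta:W\to(0,\infty)$, with $\kappa=1$ on $W'$;
\item for every $b\in W$, a family $\cS(b)$ of at most $h$ classes, whose union we denote by $D(b)$;
\item a function $\pi:W\times W\to[0,\infty)$ that vanishes on non-adjacent pairs;
\end{itemize}
such that the following hold for all $b,x\in W$.
\begin{enumerate}
\item[(1)] $\sum_{b'}\pi(b',x)\le\mu(x)$, with equality if $x\in W'$.
\item[(2)] $\sum_{x'}\pi(b,x')\le4\mu(b)$, and $\sum_{x'\in R}\pi(b,x')\le\delta\mu(b)$ for every class $R$.
\item[(3)] $\pi(b,x)\le\mu(b)\kappa(b)\,\mu(x)\beta(x)$, with equality if $x\in N(b)\setminus D(b)$.
\item[(4)] For every $t>0$, we have $\chi_f(\{x'\in W':t\le\beta(x')\le2t\})\le M'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L=2/\min_{v\in W}\mu(v)$. Take a non-negative variable $\pi(b,x)$ for each ordered pair of adjacent vertices of $W$. Subject to the inequalities in (1) and (2), maximize
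\[
\sum_{(b,x)}\pi(b,x)\left(1-\ln\frac{\pi(b,x)}{L\mu(b)\mu(x)}\right),
\]
where $0\ln0=0$. The feasible region is a polytope containing a point with all coordinates positive. Each summand has derivative $+\infty$ at $0$, so all coordinates of a maximizer are positive. The constraints are linear, so the Karush--Kuhn--Tucker conditions hold at a maximizer. After exponentiating the multipliers, they say that for adjacent $b,x$,
\begin{equation}\label{eq:product}
\pi(b,x)=\mu(b)\kappa(b)\,\mu(x)\beta(x)\prod_{R\ni x}\lambda(b,R),
\end{equation}
where $\kappa(b)$, $\beta(x)/L$, and $\lambda(b,R)$ lie in $(0,1]$. These three factors correspond, respectively, to the constraints on the flow out of $b$, into $x$, and from $b$ into $R$. Each factor equals $1$ unless its constraint is tight.

Let $\cS(b)$ consist of the classes $R$ with $\sum_{x\in R}\pi(b,x)=\delta\mu(b)$. Each coloring contributes at most $4/\delta$ of them, so $|\cS(b)|\le h$. Now (2) holds by construction, and (3) follows from \eqref{eq:product}. Every class in $\cS(b)$ contains a neighbor of $b$, and therefore does not contain $b$.

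Let $H$ be the set of $b\in W$ with $\sum_x\pi(b,x)=4\mu(b)$. The total flow is at most $1$, so $\mu(H)\le1/4$. Let $W'$ be the set of $x\in W\setminus H$ with $\sum_b\pi(b,x)=\mu(x)$, and let $W_0=W\setminus(H\cup W')$. Then (1) holds, and $\kappa=1$ on $W'$.

For the rest of the proof, \emph{activate} each class independently with probability $1/2$.

\medskip
\noindent\textbf{The measure of $W'$.}
On $W_0$ we have $\kappa=1$ and $\beta=L$. If $b,x\in W_0$ are adjacent, then $x\in D(b)$, since otherwise $\pi(b,x)=L\mu(b)\mu(x)>\mu(x)$. Consider the vertices $v\in W_0$ such that all classes containing $v$ are active and all classes in $\cS(v)$ are inactive. They form an independent set, and each vertex of $W_0$ belongs to this set with probability at least $2^{-m-h}$. Hence $\chi_f(W_0)\le2^{m+h}$. It follows that $\mu(W_0)\le1/4$, and so $\mu(W')\ge1/2$.

\medskip
\noindent\textbf{Proof of (4).}
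Define a random weighting, equal to zero outside $W$, by
\[
\nu(b)=\mu(b)\kappa(b)\prod_{R\text{ active}}\lambda(b,R).
\]
Fix $x\in W'$, and condition on the event that its $m$ classes are active. For every $b\in N(x)\cap W$, equation \eqref{eq:product} gives $\beta(x)\nu(b)\le\pi(b,x)/\mu(x)$. Equality holds when all classes of $\cS(b)$ not containing $x$ are inactive, which has probability at least $2^{-h}$.

By (1), the random variable $\xi=\beta(x)\nu(N(x))$ therefore lies in $[0,1]$ and has conditional expectation at least $2^{-h}$. So $\xi\ge2^{-h-1}$ with conditional probability at least $2^{-h-1}$. Consequently, every $x\in W'$ with $t\le\beta(x)\le2t$ satisfies
\[
2^{-h-2}/t\le\nu(N(x))\le1/t
\]
with probability at least $2^{-m-h-1}$. For each outcome $\nu$, the vertices satisfying these inequalities form a set of fractional chromatic number at most $16(h+2)M$, by Lemma~\ref{lem:degrees}. Observation~\ref{obs:fractional}(3) gives (4).
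\end{proof}

\section{Growing trees along a flow}\label{sec:trees}

The goal of this section is the following theorem.

\begin{theorem}\label{th:dichotomy}
For every forest $F$, every $d\in\bN$, and every $M\ge1$ there exists $A(F,d,M)\ge1$ with the following property. If $\uc(G)\le M$ and $\chi_f(G)>A(F,d,M)$, then for any $d$ proper colorings of $G$ there is a rainbow induced copy of $F$ in $G$.
\end{theorem}

We formulate an inductive statement in Section~\ref{sec:statement}, and prove it in Section~\ref{sec:step}.

\subsection{The inductive statement}\label{sec:statement}

Choose $s\in\bN$ such that $F$ is an induced subgraph of $T_s$, and put
\[
g_n=d(s+2)^{s-n}\quad\text{for }0\le n\le s.
\]
For $n<s$ we have
\begin{equation}\label{eq:g}
g_n>d\qquad\text{and}\qquad\frac{g_n-1}{s+1}\ge g_{n+1}.
\end{equation}

Throughout the section, $G$ is a graph with $\uc(G)\le M$, and $\varphi_1,\ldots,\varphi_d$ are proper colorings of $G$ for which \emph{no induced copy of $T_s$ is rainbow}. All constants depend only on $s$, $d$, and $M$.

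\begin{definition}
Let $m\ge d$, let $W\subseteq V(G)$, and let $\varphi_{d+1},\ldots,\varphi_m$ be proper colorings of $G[W]$. A \emph{good tree} for $\varphi_1,\ldots,\varphi_m$ is a rooted induced copy $Z$ of $T_n$ in $G[W]$, for some $0\le n<s$, such that
\begin{enumerate}
\item[(1)] each of $\varphi_1,\ldots,\varphi_m$ is injective on $Z$; and
\item[(2)] for at least $g_n$ indices $i\in[m]$, the maximum of $\varphi_i$ on $Z$ is attained at the root.
\end{enumerate}
The \emph{type} of $Z$ is the pair $(n,I)$, where $I$ is the set of all indices $i\in[m]$ for which the root attains the maximum.
\end{definition}

We use the same letter for a tree and its vertex set. A good tree has fewer than $2^s$ vertices.

\begin{lemma}\label{lem:induction}
For every integer $m$ with $d\le m\le g_0$ there exist $K_m\ge1$ and $\eta_m>0$ with the following property. Let $\mu$ be an $\eta_m$-diffuse measure with support $W$, and let $\varphi_{d+1},\ldots,\varphi_m$ be proper colorings of $G[W]$. Then there is a random good tree $Z$ for $\varphi_1,\ldots,\varphi_m$ such that
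\[
\Pr[v\in Z]\le K_m\,\mu(v)\qquad\text{for all }v\in W.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:dichotomy}, assuming Lemma~\ref{lem:induction}]
Suppose that no induced copy of $F$ is rainbow. Then the same is true of $T_s$, so the lemma applies. When $m=d$ there are no good trees, because $g_n>d$ for all $n<s$. So $G$ has no $\eta_d$-diffuse measure. By Observation~\ref{obs:fractional}(4), we have $\chi_f(G)<1/\eta_d$, and we can take $A(F,d,M)=\max\{1,1/\eta_d\}$.
\end{proof}

\subsection{The inductive step}\label{sec:step}

\begin{proof}[Proof of Lemma~\ref{lem:induction}]
We use downward induction on $m$. If $m=g_0$, then every single vertex is a good tree. We choose it according to $\mu$ and take $K_m=\eta_m=1$.

Now let $d\le m<g_0$ and write $K=K_{m+1}$. Define, in this order,
\[
\tau=s2^{m+1},\qquad
\gamma=\frac1{4\tau K},\qquad
r=\left\lceil\frac{8Ms}{\gamma}\right\rceil,\qquad
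\delta=\frac{\gamma}{64r^2m}.
\]
Let $h$ and $M'$ be as in Lemma~\ref{lem:flow}. Choose $\Lambda\in\bN$ so that
\[
\varepsilon:=2^{1-\Lambda}\le\frac{\gamma}{64r^22^s},
\]
and put
\[
q=\frac{\gamma}{64r^22^s(m+h)},\qquad p=\frac{q^m}{\Lambda M'}.
\]
We prove the statement with
\[
K_m=\max\{4\tau K,\ 16(r+1)/\gamma\},\qquad
\eta_m=\min\{2^{-m-h-2},\ p\,\eta_{m+1}/4\}.
\]
Given $\mu$ and the colorings, apply Lemma~\ref{lem:flow} to obtain $W'$, $\kappa$, $\beta$, $\cS$, $D$, and $\pi$. Below, the word \emph{class} always refers to $\varphi_1,\ldots,\varphi_m$.

\medskip
\noindent\textbf{Step 1: a new coloring.}
Define the \emph{level} of $x\in W'$ by $\ell(x)=\lfloor-\log_2\beta(x)\rfloor$. By Lemma~\ref{lem:flow}(4), the vertices of any one level form a set of fractional chromatic number at most $M'$. Make the following random choices, all independently.
\begin{itemize}
\item In each level, choose an independent set that contains each vertex of the level with probability exactly $1/M'$.
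\item Choose a residue modulo $\Lambda$ uniformly.
\item Activate each class with probability $q$.
\end{itemize}
Let $Y$ consist of the vertices $x\in W'$ such that $x$ lies in the chosen independent set of its level, $\ell(x)$ has the chosen residue, and all $m$ classes containing $x$ are active. Then $\ell$ is a proper coloring of $G[Y]$. For $x\in W'$ and any class $R$ not containing $x$, we have
\begin{equation}\label{eq:Y}
\Pr[x\in Y]=p,\qquad \Pr[x\in Y\text{ and $R$ is active}]=pq.
\end{equation}

If $\mu(Y)\ge p/4$, then the normalized restriction of $\mu$ to $Y$ is $\eta_{m+1}$-diffuse. For each such $Y$, apply the induction hypothesis with $\varphi_{m+1}=\ell$. It gives a random good tree $Z_Y\subseteq Y$ for $\varphi_1,\ldots,\varphi_{m+1}$ such that $\Pr[v\in Z_Y\mid Y]\le K\mu(v)/\mu(Y)$ for all $v\in Y$. Combine these into a measure $\zeta$ on rooted trees:
\[
\zeta(Z)=\bE\left[\mathbf 1_{\mu(Y)\ge p/4}\cdot\frac{\mu(Y)}p\cdot\Pr[Z_Y=Z\mid Y]\right].
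\]
Since $\bE[\mu(Y)]=p\mu(W')\ge p/2$, the total mass of $\zeta$ is at least $1/4$. By \eqref{eq:Y},
\begin{equation}\label{eq:congestion}
\zeta(v\in Z)\le K\mu(v)\qquad\text{for all }v\in W.
\end{equation}
A tree $Z_Y$ can meet only active classes. So \eqref{eq:Y} also gives, for every $x\in W'$ and every class $R$ not containing $x$,
\begin{equation}\label{eq:avoid}
\zeta(x\in Z\text{ and }Z\cap R\ne\emptyset)\le Kq\,\mu(x).
\end{equation}

There are at most $\tau$ types. Restrict $\zeta$ to the trees of a single type $(n,I)$ that has mass at least $1/(4\tau)$. Inequalities \eqref{eq:congestion} and \eqref{eq:avoid} remain valid.

If $m+1\notin I$, then these trees are good for $\varphi_1,\ldots,\varphi_m$. Normalizing $\zeta$ then proves the lemma, since $K_m\ge4\tau K$. So assume that $m+1\in I$.

\medskip
\noindent\textbf{Step 2: trees with a given root.}
For $x\in W$, let $Q_x$ be the restriction of $\zeta/(K\mu(x))$ to the trees rooted at $x$. By \eqref{eq:congestion}, its total mass $\|Q_x\|$ is at most $1$. It vanishes for $x\notin W'$. These measures have the following properties.
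\begin{enumerate}
\item[(Q1)] $\sum_x\mu(x)\|Q_x\|\ge\gamma$.
\item[(Q2)] $\sum_x\mu(x)Q_x(v\in Z)\le\mu(v)$ for every $v\in W$.
\item[(Q3)] $Q_x(Z\setminus\{x\}\text{ meets }R)\le q$ for every $x$ and every class $R$.
\item[(Q4)] If $Q_x(Z)>0$, then $Z\subseteq W'$, and $\beta(x)\le\varepsilon\beta(w)$ for every $w\in Z\setminus\{x\}$.
\end{enumerate}
Property (Q1) follows from the choice of the type, and (Q2) is \eqref{eq:congestion}. Property (Q3) is \eqref{eq:avoid} when $x\notin R$. When $x\in R$, the event in (Q3) is impossible, because the colorings are injective on $Z$. For (Q4), the levels of the vertices of $Z$ are distinct and congruent modulo $\Lambda$, and the root has the largest level since $m+1\in I$. Hence $\ell(w)\le\ell(x)-\Lambda$, which gives $\beta(w)\ge2^{\Lambda-1}\beta(x)$.

\medskip
\noindent\textbf{Step 3: a random star of trees.}
Choose a vertex $b$ according to $\mu$. Given $b$, perform $r$ independent \emph{trials}. A trial outputs a tree $Z$ with root $x$ with probability
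\[
\frac{\pi(b,x)}{4\mu(b)}\,Q_x(Z),
\]
and fails with the remaining probability. This is well defined by Lemma~\ref{lem:flow}(2). If trial $j$ succeeds, denote its tree by $Z_j$ and its root by $x_j$. Note that $x_j$ is adjacent to $b$.

By Lemma~\ref{lem:flow}(1) and (Q1), each trial succeeds with probability $\frac14\sum_x\mu(x)\|Q_x\|\ge\gamma/4$. The number of successes is at most $r$ and has expectation at least $r\gamma/4$. Therefore
\begin{equation}\label{eq:successes}
\Pr[\text{at least $r\gamma/8$ trials succeed}]\ge\gamma/8 .
\end{equation}
Recall that $r\gamma/8\ge Ms$.

\medskip
\noindent\textbf{Step 4: unwanted coincidences and edges.}
We define four bad events, and show that each has probability at most $\gamma/64$. The indices $j\ne j'$ always refer to successful trials.

\smallskip
\noindent(B1) \emph{Two roots $x_j,x_{j'}$ lie in a common class.}

Condition on $b$ and trial $j'$. By Lemma~\ref{lem:flow}(2), trial $j$ has its root in one of the $m$ classes of $x_{j'}$ with probability at most $m\delta$. So (B1) has probability at most $r^2m\delta=\gamma/64$.

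\smallskip
\noindent(B2) \emph{For some $j$, a non-root vertex of $Z_j$ lies in a class that contains $u$ or belongs to $\cS(u)$, where $u=b$ or $u\in Z_{j'}$ for some $j'\ne j$.}

Condition on $b$ and all trials other than $j$. This determines a list of at most $r2^s(m+h)$ classes. By (Q3), the non-root vertices of trial $j$ meet any given class with probability at most $q$. So (B2) has probability at most $r^22^s(m+h)q=\gamma/64$.

\smallskip
\noindent(B3) \emph{A non-root vertex of some $Z_j$ lies in $N(b)\setminus D(b)$.}

Fix $x\ne w$ with $Q_x(w\in Z)>0$. For every $b\in W$ with $w\in N(b)\setminus D(b)$, Lemma~\ref{lem:flow}(3) and (Q4) give
\[
\pi(b,x)\le\mu(b)\kappa(b)\mu(x)\beta(x)
\le\varepsilon\mu(x)\cdot\mu(b)\kappa(b)\beta(w)
=\varepsilon\mu(x)\frac{\pi(b,w)}{\mu(w)}.
\]
By Lemma~\ref{lem:flow}(1), the sum of $\pi(b,x)$ over all such $b$ is at most $\varepsilon\mu(x)$. Hence, for one trial, the probability of the event is at most
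\[
\sum_x\sum_{w\ne x}Q_x(w\in Z)\,\varepsilon\mu(x)\le2^s\varepsilon .
\]
So (B3) has probability at most $r2^s\varepsilon\le\gamma/64$.

\smallskip
\noindent(B4) \emph{A non-root vertex of some $Z_j$ lies in $N(u)\setminus D(u)$, where $u\in Z_{j'}$ and $j'\ne j$.}

Condition on $b$ and trial $j'$, and fix $u\in Z_{j'}$. By Lemma~\ref{lem:flow}(3), (Q4), and (Q2), the probability that a given vertex $w$ is a non-root vertex in trial $j$ is
\[
\sum_{x\ne w}\frac{\pi(b,x)}{4\mu(b)}Q_x(w\in Z)
\le\frac14\sum_{x\ne w}\mu(x)\beta(x)Q_x(w\in Z)
\le\frac\varepsilon4\,\mu(w)\beta(w).
\]
Since $u\in W'$, we have $\kappa(u)=1$. Items (3) and (2) of Lemma~\ref{lem:flow} therefore give
\[
\sum_{w\in(W\cap N(u))\setminus D(u)}\mu(w)\beta(w)\le\sum_{w}\frac{\pi(u,w)}{\mu(u)}\le4 .
\]
So each choice of $j$, $j'$, and $u$ contributes at most $\varepsilon$. Hence (B4) has probability at most $r^22^s\varepsilon\le\gamma/64$.

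\medskip
\noindent\textbf{Step 5: choosing the new root.}
Let $\Omega$ be the event that at least $Ms$ trials succeed and none of (B1)--(B4) occurs. By \eqref{eq:successes} and Step 4, $\Pr[\Omega]\ge\gamma/16$. Fix an outcome in $\Omega$.

First, the vertex $b$ and the vertices of the trees $Z_j$ receive pairwise distinct colors under each of $\varphi_1,\ldots,\varphi_m$. Within a single tree this holds by definition. For two roots it follows from the absence of (B1), and for $b$ and a root it follows from their adjacency. All remaining pairs are covered by the absence of (B2). In particular, the trees are disjoint and do not contain $b$.

Second, since (B2), (B3), and (B4) do not occur, a non-root vertex of $Z_j$ is adjacent neither to $b$ nor to any vertex of another tree.

Finally, the roots lie in $N(b)$, and $\chi_f(N(b))\le M$. By Observation~\ref{obs:fractional}(1), some $s$ of the roots are pairwise non-adjacent. Their trees, together with $b$, induce exactly the tree $J$ of Observation~\ref{obs:binomial}(2).

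For every $i\in I\setminus\{m+1\}$, the maximum of $\varphi_i$ on each $Z_j$ is at its root. So the maximum of $\varphi_i$ on $J$ is attained at $b$ or at one of the $s$ roots. By the pigeonhole principle and \eqref{eq:g}, one of these $s+1$ vertices, say $z$, attains the maximum for at least
\[
\frac{|I|-1}{s+1}\ge\frac{g_n-1}{s+1}\ge g_{n+1}
\]
indices $i\in[m]$. Let $Z^*$ be an induced copy of $T_{n+1}$ in $J$ rooted at $z$. This copy is rainbow, so our standing assumption forces $n+1<s$. Thus $Z^*$ is a good tree for $\varphi_1,\ldots,\varphi_m$.

It remains to bound the probability that $Z^*$ contains a given vertex $v$. Without conditioning, $b=v$ with probability $\mu(v)$. By Lemma~\ref{lem:flow}(1) and (Q2), each trial produces a tree containing $v$ with probability at most $\mu(v)$. Hence
\[
\Pr[v\in Z^*\mid\Omega]\le\frac{(r+1)\mu(v)}{\gamma/16}\le K_m\,\mu(v).
\]
So $Z^*$, conditioned on $\Omega$, is the required random tree.
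\end{proof}

\section{Forbidden forests and fractional \texorpdfstring{$\chi$}{chi}-boundedness}\label{sec:forests}

In this section, we remove the assumption on uniquely covered sets from Theorem~\ref{th:dichotomy}. We then derive Theorem~\ref{th:main} and its consequences.

\begin{proof}[Proof of Theorem~\ref{th:rainbow}]
We may assume that $F$ is a tree with $t\ge2$ vertices. Number its vertices $1,\ldots,t$ so that every $j<t$ has exactly one neighbor $p(j)$ with $p(j)>j$.

We use induction on $k$. For $k=1$ we can take $C=1$. Let $k\ge2$, and let $C_0\ge1$ be the constant for $k-1$. Define
\[
a_t=1,\qquad a_j=A\bigl(F,\ d,\ 4^{d+t}C_0\,a_{j+1}\bigr)\quad\text{for }j=t-1,\ldots,1,
\]
where $A$ is given by Theorem~\ref{th:dichotomy}. We show that $C=a_1$ works.

Suppose that $\omega(G)\le k$ and $\chi_f(G)>a_1$, and that no induced copy of $F$ is rainbow under the proper colorings $\varphi_1,\ldots,\varphi_d$. By the induction hypothesis, $\chi_f(N(b))\le C_0$ for every vertex $b$.

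\medskip
\noindent\textbf{Nested covers.}
We construct sets $V(G)=V_1\supseteq V_2\supseteq\cdots\supseteq V_t$ with $\chi_f(V_j)>a_j$, and sets $B_j\subseteq V_j\setminus V_{j+1}$ for $j<t$, with the following properties.
\begin{enumerate}
\item[(a)] Every $x\in V_{j+1}$ has exactly one neighbor $c_j(x)$ in $B_j$.
\item[(b)] Adjacent vertices of $V_{j+1}$ have different values of $c_j$.
\item[(c)] If $\psi$ is one of $\varphi_1,\ldots,\varphi_d,c_1,\ldots,c_{j-1}$, then $\psi(c_j(x))\ne\psi(y)$ for all $x,y\in V_{j+1}$.
\end{enumerate}

Suppose that $V_j$ has been constructed, where $j<t$. Apply Theorem~\ref{th:dichotomy} to $G[V_j]$. Since there is no rainbow induced $F$, we obtain a set $X\subseteq V_j$ that is uniquely covered by some $B_j\subseteq V_j\setminus X$ and satisfies
\[
\chi_f(X)>4^{d+t}C_0\,a_{j+1}.
\]
This defines $c_j$ on $X$. We now make the following random choices, all independently.
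\begin{itemize}
\item For each $b\in B_j$, choose an independent subset of $N(b)\cap X$ that contains each vertex of $N(b)\cap X$ with probability $1/C_0$.
\item For each function $\psi$ listed in (c), mark each of its values with probability $1/2$.
\end{itemize}
Let $Y$ consist of the vertices $x\in X$ that lie in the independent set chosen for $c_j(x)$ and for which, for every $\psi$, the value $\psi(x)$ is marked and the value $\psi(c_j(x))$ is not.

The vertices $x$ and $c_j(x)$ are adjacent and lie in $V_j$. So $\psi(x)\ne\psi(c_j(x))$ for every $\psi$, either because $\psi$ is a proper coloring or by (b) at an earlier stage. Thus each $x\in X$ belongs to $Y$ with probability at least $4^{-d-t}/C_0$. By Observation~\ref{obs:fractional}(3), some outcome has $\chi_f(Y)>a_{j+1}$. Take this outcome as $V_{j+1}$. Properties (a), (b), and (c) hold by construction.

\medskip
\noindent\textbf{The tree.}
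Choose any $x_t\in V_t$, and define $x_j=c_j(x_{p(j)})$ for $j=t-1,\ldots,1$. Then $x_j\in B_j\subseteq V_j$ for $j<t$, so these vertices are well defined and distinct.

If $j<j'$, then both $x_{p(j)}$ and $x_{j'}$ lie in $V_{j+1}$. Hence (c) gives
\begin{equation}\label{eq:distinct}
\psi(x_j)\ne\psi(x_{j'})\qquad\text{for all }\psi\in\{\varphi_1,\ldots,\varphi_d,c_1,\ldots,c_{j-1}\}.
\end{equation}
In particular, $\{x_1,\ldots,x_t\}$ is rainbow.

Now let $i<j$. By (a), the vertex $x_j$ is adjacent to $x_i$ if and only if $c_i(x_j)=x_i$, that is, if and only if $c_i(x_j)=c_i(x_{p(i)})$. By \eqref{eq:distinct}, the function $c_i$ is injective on $\{x_{i+1},\ldots,x_t\}$, so this happens exactly when $j=p(i)$. Therefore $x_1,\ldots,x_t$ induce a rainbow copy of $F$, a contradiction.
\end{proof}

Theorem~\ref{th:main} follows by taking $d=1$ and any proper coloring.

\begin{corollary}\label{cor:linear}
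For every forest $F$ and every $k\in\bN$ there exists $C$ such that every $n$-vertex $F$-free graph $G$ with $\omega(G)\le k$ satisfies
\[
\alpha(G)\ge n/C\qquad\text{and}\qquad\chi(G)\le1+C\ln n.
\]
\end{corollary}
\begin{proof}
The first inequality follows from Theorem~\ref{th:main} and Observation~\ref{obs:fractional}(1). For the second, repeatedly remove a largest independent set. After $j$ rounds, at most $ne^{-j/C}$ vertices remain.
\end{proof}

We also obtain a complete description of the fractionally $\chi$-bounded classes that are defined by finitely many forbidden induced subgraphs.

\begin{corollary}\label{cor:finite}
Let $\cH$ be a finite set of graphs. The class of graphs with no induced subgraph in $\cH$ is fractionally $\chi$-bounded if and only if $\cH$ contains a forest.
\end{corollary}
\begin{proof}
Sufficiency is Theorem~\ref{th:main}. If every member of $\cH$ contains a cycle, then the class contains all graphs of sufficiently large girth. Among these there are triangle-free graphs $G$ with $\alpha(G)/|V(G)|$ arbitrarily small \cite{Erd59}.
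\end{proof}

\section{Boolean functions and fractional \texorpdfstring{$\chi$}{chi}-boundedness}\label{sec:boolean}

In this section, we prove Theorem~\ref{th:boolean} and show that its hypotheses and its conclusion cannot be improved in the obvious ways. The link with Theorem~\ref{th:rainbow} is that intersecting a graph with a complete multipartite graph provides a proper coloring, and rainbow sets lose no edges in the intersection.

\begin{proof}[Proof of Theorem~\ref{th:boolean}]
By enlarging $F$, we may assume that it is a tree with at least three vertices. Then complete graphs and edgeless graphs are $F$-free. We may also assume that $d\ge1$. The class $f(\cX,\cE,\ldots,\cE)$ is closed under taking induced subgraphs, so it suffices to consider its members.

Let $G=f(H,E_1,\ldots,E_d)$, where $H$ is $F$-free and the $E_i$ are equivalence graphs. Let $k=\omega(G)$, and let $C=C(F,k,d)$ be given by Theorem~\ref{th:rainbow}.

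For $\sigma\in\zo^d$, let $G_\sigma$ be the spanning subgraph of $G$ formed by the edges whose adjacency pattern in $E_1,\ldots,E_d$ is $\sigma$. The function $f(\cdot,\sigma)$ is constant or the identity. Hence
\[
G_\sigma=H_\sigma\wedge\bigwedge_{i:\,\sigma_i=1}E_i\wedge\bigwedge_{i:\,\sigma_i=0}\overline{E_i},
\]
where $H_\sigma$ is edgeless, complete, or equal to $H$. In each case $H_\sigma$ is $F$-free.

Let $X$ be the vertex set of a component of $G_\sigma$. If $\sigma_i=1$, then $X$ is a clique in $E_i$, and we let $\varphi_i$ be any injective coloring of $X$. If $\sigma_i=0$, we let $\varphi_i$ color each vertex by its component in $E_i$. These are $d$ proper colorings of $G_\sigma[X]$.

On every rainbow subset of $X$, the graphs $G_\sigma$ and $H_\sigma$ coincide. So $G_\sigma[X]$ has no rainbow induced copy of $F$. Its clique number is at most $k$, and thus Theorem~\ref{th:rainbow} gives $\chi_f(G_\sigma[X])\le C$. Since $G=\bigvee_\sigma G_\sigma$, Observation~\ref{obs:union} yields $\chi_f(G)\le C^{2^d}$.
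\end{proof}

By Observation~\ref{obs:union}, the conclusion extends to unions of any fixed number of graphs of this kind, with possibly different forbidden forests.

\begin{remark}\label{rem:sharp}
The graph $F$ must be a forest, by Corollary~\ref{cor:finite}. Monotonicity cannot be dropped either: if $F$ consists of three isolated vertices, then the complements of $F$-free graphs are all the triangle-free graphs.

Moreover, $\chi_f$ cannot be replaced by $\chi$ in Theorems~\ref{th:rainbow} and~\ref{th:boolean}. We recall the example behind the results of \cite{KT92,CKS25}. The \emph{shift graph} has vertices $(i,j)$ with $1\le i<j\le n$, and $(i,j)$ is adjacent to $(j,l)$. It is triangle-free, and its chromatic number is at least $\log_2n$ \cite{EH68}. It equals $H\wedge\overline{E_1}\wedge\overline{E_2}$, where $H$ is the line graph of $K_n$, and $E_1$ and $E_2$ join the pairs with the same first and the same second coordinate, respectively. The graph $H$ is claw-free. Hence no induced claw of the shift graph is rainbow under the two coordinate colorings.
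\end{remark}

\section{Conclusions}

We proved that excluding an induced forest bounds the fractional chromatic number in terms of the clique number. The bound persists under Boolean combinations with equivalence graphs that are monotone in the forest-free graph.

The \GS{} conjecture for the ordinary chromatic number remains open. By Theorem~\ref{th:main}, any counterexample has bounded fractional chromatic number, and its chromatic number grows at most logarithmically in the number of vertices. Remark~\ref{rem:sharp} shows where a new idea is needed: our proof always produces rainbow trees, and shift graphs have no large ones other than paths. A natural next case is that of graphs with a proper coloring in which every neighborhood sees a bounded number of colors.

We made no attempt to optimize the constants, and the bounds produced by the proof are very large. It would be interesting to know whether the fractional chromatic number of $F$-free graphs is bounded by a polynomial in the clique number. This would imply the Erd\H{o}s--Hajnal conjecture for forests, since $|V(G)|\le\alpha(G)\chi_f(G)$.

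\end{document}
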